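\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\epsilon}{\varepsilon}

\title[Generic transitivity beyond the $C^1$ topology]
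{Generic transitivity for incompressible flows beyond the $C^1$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that a $C^r$ generic incompressible flow on a closed
  connected manifold of dimension $d$ is transitive, and even
  topologically weakly mixing, whenever $1\le r<d-2$. A $C^r$ generic
  volume-preserving diffeomorphism is transitive whenever
  $1\le r<d-1$. Thus, for every finite $r$, the volume-preserving
  quasi-ergodic hypothesis is true in all sufficiently high
  dimensions, although KAM theory refutes it in each fixed dimension
  for large $r$. Both results follow from a $C^r$ connecting lemma
  which assumes nothing about the dynamics except the preservation of
  volume, and which bounds the connecting time by a power of the size
  of the perturbation.
\end{abstract}

\maketitle

\noindent
\textbf{Keywords:} generic incompressible flows, connecting lemma,
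quasi-ergodic hypothesis, transitivity, invariant tori.

\bigskip

\noindent
\textbf{\textup{2020} Mathematics Subject Classification:}
Primary: 37C20; Secondary: 37C10, 37C05, 37J40.

\tableofcontents

\section{Introduction}
\label{sec:intro}

A divergence-free vector field on a closed manifold describes the
steady motion of an incompressible fluid. By Poincar\'e's Recurrence
Theorem, almost every particle of the fluid comes back close to its
initial position. A much harder question is whether, for a typical
field, some particle visits the whole manifold. The assertion that
one does is the volume-preserving form of the \emph{quasi-ergodic
hypothesis} of the Ehrenfests and Birkhoff; see \cite{Her98}. Its
truth depends on the topology in which the word ``typical'' is
understood.

In low regularity the hypothesis holds. Oxtoby and Ulam \cite{OU}
proved that a generic volume-preserving homeomorphism is ergodic.
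Building on the closing lemma \cite{PR} and on Hayashi's connecting
lemma \cite{Hay}, Bonatti and Crovisier \cite{BC} proved that a $C^1$
generic volume-preserving diffeomorphism is transitive. The symplectic
case was treated in \cite{ABC}, and incompressible flows were treated
by Bessa \cite{Bes}.

A good deal more is known about $C^1$ generic conservative systems.
Araujo and Bessa \cite{AB} showed that a generic incompressible flow
on a $3$-manifold, unless it is Anosov, has zero Lyapunov exponents
almost everywhere and dense elliptic orbits. These are the
counterparts of theorems of Bochi-Ma\~n\'e \cite{Boc} and Newhouse
\cite{New} on surfaces. Avila, Crovisier and Wilkinson \cite{ACW}
showed that a generic volume-preserving diffeomorphism with positive
metric entropy is ergodic. All these proofs use perturbations on very
small scales, and rely on the fact that rescaling does not increase
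the $C^1$ size of a perturbation. This fact has no analogue for
$r>1$.

In high regularity the hypothesis is false. The theorems of
Cheng-Sun \cite{CS}, Herman (see \cite{Yoc}) and Xia \cite{Xia}
produce invariant tori of codimension one which survive all
conservative perturbations that are small in the $C^r$ topology, for
$r$ large in terms of the dimension. Such tori confine the orbits.

Between these two regimes much less is known. Converse KAM theory
shows how to destroy invariant circles and Lagrangian tori of
integrable systems in finite smoothness \cite{Her83,CW}. There are
$C^r$ generic results for partially hyperbolic systems, such as
\cite{HHU}. On surfaces there are a $C^\infty$ closing lemma
\cite{AI} and a transitivity theorem for the semigroup generated by a
generic pair of maps \cite{KN}. To our knowledge, however, the
transitivity of a $C^r$ generic conservative flow or diffeomorphism
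had not been established for any $r>1$ on any closed manifold of
dimension at least two.

Here we establish it for every finite $r$, on every closed connected
manifold whose dimension exceeds $r+2$ in the case of flows and $r+1$
in the case of diffeomorphisms. The main step is a new connecting
lemma. We first join two given open sets by means of a perturbation
which does \emph{not} preserve volume. We then make the perturbation
conservative without changing it along the connecting orbit. In high
dimension this orbit leaves so much room that the correction is small
together with many of its derivatives.

\subsection{Definitions and statement of the results}
\label{sec:statements}

Throughout, $M$ is a $C^\infty$ closed connected Riemannian manifold
of dimension $d\ge3$, and $\mu$ is a $C^\infty$ volume form with
$\mu(M)=1$. Divergences on $M$ are taken with respect to $\mu$. The
flow of a vector field $X$ is written $X^t$.

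For real $s\ge0$ we write $\|\cdot\|_s$ for the $C^s$ norm, which is
the usual H\"older norm when $s$ is not an integer. For an integer
$r\ge1$, and for $r=\infty$, let $\fX^r_\mu(M)$ be the space of $C^r$
divergence-free vector fields and $\Diff^r_\mu(M)$ the space of $C^r$
volume-preserving diffeomorphisms. For non-integer $r>1$, the same
symbols denote the $C^r$ vector fields and diffeomorphisms which are
$C^r$ limits of elements of $\fX^\infty_\mu(M)$ and
$\Diff^\infty_\mu(M)$. With the $C^r$ topology all of these are Baire
spaces. Moreover $\fX^\infty_\mu(M)$ is dense in $\fX^r_\mu(M)$ for
every $r\ge1$; for integer $r$ see \cite{Zup}. Vector fields are
allowed to have singularities.

A flow is \emph{transitive} if for all nonempty open sets $U,V$ there
is $t>0$ with $X^t(U)\cap V\neq\emptyset$, and similarly for a
diffeomorphism. Equivalently, the points with dense forward orbit
form a residual subset of $M$. A flow is \emph{topologically weakly
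mixing} if for all nonempty open sets $U_1,V_1,U_2,V_2$ there is a
single $t>0$ such that
\begin{equation}\label{eq:wm}
  X^t(U_1)\cap V_1\neq\emptyset
  \quad\text{and}\quad
  X^t(U_2)\cap V_2\neq\emptyset .
\end{equation}

The earlier results closest to ours are the following two. Neither is
used in our proofs.

\begin{theorem}[Bonatti-Crovisier \cite{BC}]\label{thm:BC}
  The transitive diffeomorphisms form a residual subset of
  $\Diff^1_\mu(M)$.
\end{theorem}

\begin{theorem}[Bessa \cite{Bes}]\label{thm:Bessa}
  There is a residual subset of $\fX^1_\mu(M)$ whose elements have
  topologically mixing flows.
\end{theorem}

Our main results reach every finite degree of smoothness.

\begin{maintheorem}\label{mthm:flows}
  Let $1\le r<d-2$. There is a residual set
  $\cR\subset\fX^r_\mu(M)$ such that the flow of every $X\in\cR$ is
  topologically weakly mixing, and in particular transitive.
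\end{maintheorem}

\begin{maintheorem}\label{mthm:diffeos}
  Let $1\le r<d-1$. There is a residual set
  $\cR\subset\Diff^r_\mu(M)$ such that every $f\in\cR$ is transitive.
\end{maintheorem}

For example, transitivity is $C^2$ generic for volume-preserving
diffeomorphisms when $d\ge4$ and for incompressible flows when
$d\ge5$. It is $C^{1+\alpha}$ generic, for every $\alpha<1$, for
diffeomorphisms of $3$-manifolds and for flows on $4$-manifolds. In
these ranges a generic system has no nonconstant continuous first
integral, and no nonempty Lyapunov stable compact invariant set other
than $M$.

Orbits can also be made to pass exactly through prescribed points.

\begin{corollary}\label{cor:points}
  Let $p_1,\dots,p_m$ be distinct points of $M$. The systems having
  an orbit which passes through $p_1,\dots,p_m$ in this order are
  dense in $\fX^r_\mu(M)$ if $1\le r<d-2$, and dense in
  $\Diff^r_\mu(M)$ if $1\le r<d-1$.
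\end{corollary}

All of the above rests on the next statement, a connecting lemma with
constants that do not depend on the dynamics.

\begin{maintheorem}\label{mthm:connect}
  Let $W\subset M$ be a connected open set, let $U,V\subset W$ be
  nonempty open sets, and let $K>0$. There are constants $N_0$ and
  $C_s$, $s\ge0$, such that the following holds for every integer
  $N\ge N_0$.
  \begin{enumerate}
  \item For every $X\in\fX^1_\mu(M)$ with $\|X\|_0\le K$ there is
    $v\in\fX^\infty_\mu(M)$, supported in $W$, such that
    \[
      \|v\|_s\le C_s\,N^{s-(d-2)}\quad\text{for all } s\ge0,
    \]
    and $(X+v)^T(U)\cap V\neq\emptyset$ for some $0<T\le N^{d-2}$.
  \item For every volume-preserving homeomorphism $f$ of $M$ there is
    $v\in\fX^\infty_\mu(M)$, supported in $W$, such that
    \[
      \|v\|_s\le C_s\,N^{s-(d-1)}\quad\text{for all } s\ge0,
    \]
    and $g=v^1\circ f$ satisfies $g^k(U)\cap V\neq\emptyset$ for some
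    $1\le k\le N^{d-1}$.
  \end{enumerate}
\end{maintheorem}

In the case of maps, for instance, a perturbation of $C^r$ size
$\delta$ with $r<d-1$ joins $U$ to $V$ within
$O\big(\delta^{-(d-1)/(d-1-r)}\big)$ iterates.

The field $v$ that we construct is supported in a topological ball.
Hence the form $i_v\mu$ is exact, and the perturbation respects the
zero flux condition of KAM theory. It follows that the confinement of
orbits by tori of codimension one can never be stable under $C^r$
small perturbations with $r<d-1$, even if the system and the
perturbations are of class $C^\infty$. The number of derivatives
needed for this confinement must grow at least linearly with the
dimension.

We do not obtain ergodicity. Nor do we obtain a closing lemma, since
the points in Corollary~\ref{cor:points} have to be distinct. Note
also that Theorem~\ref{mthm:flows} is empty for $d=3$, and that our
perturbations are not symplectic.

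\subsection{Outline of the proofs and plan of the paper}
\label{sec:outline}

In Section~\ref{sec:generic} we deduce Theorems~\ref{mthm:flows}
and~\ref{mthm:diffeos} and Corollary~\ref{cor:points} from
Theorem~\ref{mthm:connect}. Transitivity needs only Baire's theorem.
For weak mixing we synchronize two orbits by a time change, and then
restore the volume by Moser's method \cite{Mos}.

The proof of Theorem~\ref{mthm:connect} for a flow goes as follows.
Take a tube from $U$ to $V$, and a vector field $w$ along the tube
which creates volume at one end, absorbs it at the other, and is
divergence-free in between.
\begin{enumerate}
\item Some orbit of $X+\epsilon w$ travels from one end of the tube
  to the other in time at most $1/\epsilon$.
\end{enumerate}
This is shown in Section~\ref{sec:transit}. The orbit may leave and
re-enter the tube many times. Volume growth of reachable sets was
used in a similar spirit by Burago, Ivanov and Novikov \cite{BIN} in
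control theory. Non-conservative perturbations of incompressible
fields appear in the work of Kryzhevich and Stepanov \cite{KS}.
\begin{enumerate}
\item[(2)] Divide the tube lengthwise into $N^{d-1}$ thin tubes. If
  $\epsilon$ is a large multiple of $N^{-(d-2)}$, then the orbit
  misses at least half of them.
\item[(3)] Send the volume back through the thin tubes that were
  missed. This gives a divergence-free perturbation, of $C^r$ size
  $O(\epsilon N^r)$, which has the same connecting orbit.
\end{enumerate}
These two steps occupy Section~\ref{sec:correction}. Placing bump
functions in the cells missed by a given set is the device by which
Bakhvalov \cite{Bak} obtained lower bounds for the error of quadrature
formulas.

\section{Generic transitivity and weak mixing}
\label{sec:generic}

In this section we take Theorem~\ref{mthm:connect} for granted. We use
two standard facts, valid for all real $s\ge1$. If smooth vector
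fields, possibly time-dependent, tend to zero in $C^s$ uniformly in
time, then their time-one maps and the inverses of these maps tend to
the identity in $C^s$. If $h_j\to\id$ in $C^s$ and $f$ is of class
$C^s$, then $h_j\circ f\to f$ in $C^s$.

\begin{lemma}\label{le:opendense}
  Let $U,V\subset M$ be nonempty open sets, and let $\cO(U,V)$ be the
  set of systems for which some point of $U$ reaches $V$ at a
  positive time. Then $\cO(U,V)$ is open and dense in $\fX^r_\mu(M)$
  for $1\le r<d-2$, and in $\Diff^r_\mu(M)$ for $1\le r<d-1$.
\end{lemma}

\begin{proof}
  Finite pieces of orbits depend continuously on the system, so the
  set is open. For density, apply Theorem~\ref{mthm:connect} with
  $W=M$ and let $N\to\infty$. In the stated ranges $\|v\|_r\to0$.
  Hence $X+v\to X$, respectively $v^1\circ f\to f$, in the $C^r$
  topology.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:diffeos}]
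  Let $\cR$ be the intersection of the sets $\cO(U,V)$, where $U$ and
  $V$ run over a countable basis of nonempty open sets.
\end{proof}

The same intersection gives generic transitivity for flows. Two more
lemmas are needed for weak mixing. The first turns a small time change
into a small incompressible perturbation.

\begin{lemma}\label{le:moser}
  Let $X\in\fX^\infty_\mu(M)$, $r\ge1$ and $q>r+1$. Let $\tau_j$ be
  smooth positive functions with $\|\tau_j-1\|_q\to0$. Then there are
  smooth diffeomorphisms $H_j$, tending uniformly to the identity,
  such that $Y_j=(H_j)_*(X/\tau_j)$ is divergence-free and
  $\|Y_j-X\|_r\to0$.
\end{lemma}

\begin{proof}
  Decreasing $q$ slightly, we may assume that it is not an integer.
  Put $\sigma_j=\tau_j/\int\tau_j\,d\mu$. The field $X/\tau_j$
  preserves the measure $\sigma_j\mu$, because $\sigma_jX/\tau_j$ is
  a constant multiple of $X$.

  Since $\sigma_j-1$ has mean zero, there is a smooth function $u_j$
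  with $\Div\grad u_j=\sigma_j-1$. The Schauder estimates give
  $\|\grad u_j\|_q\to0$. For $0\le s\le1$ set
  \[
    \sigma_{j,s}=(1-s)\sigma_j+s,
    \qquad
    \xi_{j,s}=\frac{\grad u_j}{\sigma_{j,s}} .
  \]
  Then $\partial_s\sigma_{j,s}+\Div(\sigma_{j,s}\xi_{j,s})=0$. So the
  time-one map $H_j$ of the time-dependent field $\xi_{j,s}$ sends
  $\sigma_j\mu$ to $\mu$, and $Y_j$ preserves $\mu$.

  Finally, $\xi_{j,s}\to0$ in $C^q$ uniformly in $s$, so
  $H_j^{\pm1}\to\id$ in $C^q$. As $X$ is smooth and $q-1>r$, the
  fields $Y_j=(DH_j\cdot X/\tau_j)\circ H_j^{-1}$ tend to $X$ in
  $C^r$.
\end{proof}

\begin{lemma}\label{le:cutoff}
  Let $c,L,q>0$. There is $C>0$ such that, for every $t\ge1$ and every
  curve $\Gamma\subset M$ of length at most $Lt$, there is a smooth
  function $\psi:M\to[0,1]$ with
  \[
    \psi=0\ \text{on }\Gamma,\qquad
    \int(1-\psi)\,d\mu\le\frac c2,\qquad
    \|\psi\|_q\le C\,t^{q/(d-1)} .
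  \]
\end{lemma}

\begin{proof}
  For every small $\rho>0$ there is a smooth partition of unity on
  $M$ whose elements have supports of diameter at most $\rho$ and
  $C^q$ norms $O(\rho^{-q})$, and whose supports overlap a bounded
  number of times, independently of $\rho$. Let $\psi$ be the sum of
  the elements whose supports miss $\Gamma$. Then $\psi=0$ on
  $\Gamma$, $\|\psi\|_q=O(\rho^{-q})$, and $\psi=1$ outside the closed
  $\rho$-neighborhood of $\Gamma$.

  This neighborhood is covered by at most $Lt/\rho+1$ closed balls of
  radius $2\rho$, so its volume is $O(t\rho^{d-1})$. It suffices to
  take $\rho=\kappa\,t^{-1/(d-1)}$, with $\kappa>0$ small depending
  only on $c$, $L$ and the manifold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:flows}]
  Fix nonempty open sets $U_1,V_1,U_2,V_2$. The fields which satisfy
  \eqref{eq:wm} for some $t>0$ form an open set. We show that this set
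  is dense. The theorem then follows by letting the four sets run over
  a countable basis.

  By Lemma~\ref{le:opendense} and the density of smooth fields, it is
  enough to approximate a smooth field
  $X\in\cO(U_1,V_1)\cap\cO(U_2,V_2)$. For $i=1,2$ choose $s_i>0$ and a
  closed ball $B_i\subset U_i$ such that $X^{s_i}(B_i)\subset V_i$.
  Write
  \[
    R_i(t)=B_i\cap X^{-t}(B_i),
    \qquad c=\tfrac12\,\mu(B_1)^2\mu(B_2)^2 .
  \]
  Apply the Mean Ergodic Theorem to the flow $X^t\times X^t$ and the
  indicator function of $B_1\times B_2$. It gives
  \[
    \lim_{T\to\infty}\frac1T\int_0^T
    \mu\big(R_1(t)\big)\,\mu\big(R_2(t)\big)\,dt\ \ge\ 2c .
  \]
  Hence there are arbitrarily large $t$ for which both $R_1(t)$ and
  $R_2(t)$ have volume at least $c$. Take such a $t\ge1$.

  Choose $x_1\in R_1(t)$ and let $\Gamma$ be its orbit during the time
  interval $[0,t+s_1]$. Its length is at most $Lt$, with $L$
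  independent of $t$. Let $q$ satisfy $r+1<q<d-1$, and take $\psi$
  from Lemma~\ref{le:cutoff}. By the invariance of $\mu$,
  \[
    \int_{R_2(t)}\int_0^{t+s_2}(1-\psi)\big(X^u(x)\big)\,du\,d\mu(x)
    \le (t+s_2)\,\frac c2\le\frac{t+s_2}{2}\,\mu\big(R_2(t)\big).
  \]
  So there is $x_2\in R_2(t)$ with
  \[
    I:=\int_0^{t+s_2}\psi\big(X^u(x_2)\big)\,du\ \ge\ \frac t2 .
  \]
  Define
  \[
    \tau=1+\frac{s_1-s_2}{I}\,\psi .
  \]
  Then $\|\tau-1\|_q=O(t^{-1+q/(d-1)})$, which tends to zero as
  $t\to\infty$. In particular $\tau>0$ when $t$ is large.

  The field $X/\tau$ has the same oriented orbits as $X$. The time it
  takes to go from $x$ to $X^T(x)$ is $\int_0^T\tau(X^u(x))\,du$. For
  the segment from $x_1$ to $X^{t+s_1}(x_1)$ this time is $t+s_1$,
  since $\psi$ vanishes on $\Gamma$. For the segment from $x_2$ to
  $X^{t+s_2}(x_2)$ it is $t+s_2+(s_1-s_2)=t+s_1$ as well. Thus, for
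  both values of $i$, the time $t+s_1$ map of $X/\tau$ sends a point
  of $B_i$ into $X^{s_i}(B_i)$.

  Now let $t\to\infty$ along a sequence of admissible times and apply
  Lemma~\ref{le:moser}. We obtain divergence-free fields $Y_j\to X$ in
  $C^r$, conjugate to these time changes by diffeomorphisms
  $H_j\to\id$. The sets $B_i\subset U_i$ and $X^{s_i}(B_i)\subset V_i$
  are compact and independent of $j$. For large $j$ their images under
  $H_j$ are therefore still contained in $U_i$ and $V_i$, and $Y_j$
  satisfies \eqref{eq:wm} at some positive time.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:points}]
  By Theorems~\ref{mthm:flows} and~\ref{mthm:diffeos} it is enough to
  approximate a transitive system. Take a dense forward orbit. Every
  tail of this orbit is also dense, because a bounded piece of orbit
  is nowhere dense. Hence the orbit contains points $x_1,\dots,x_m$,
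  in this order, with $x_i$ as close to $p_i$ as we wish.

  Take disjoint charts around the points $p_i$ in which $\mu$ is the
  Lebesgue measure. In each chart, each constant coordinate field
  agrees near $p_i$ with a smooth divergence-free field compactly
  supported in the chart: cut off a primitive of the associated closed
  $(d-1)$-form. The time-one map of a suitable small linear
  combination of these fields is a diffeomorphism
  $H\in\Diff^\infty_\mu(M)$ with $H(x_i)=p_i$ for all $i$.

  As the $x_i$ tend to the $p_i$, we have $H\to\id$ in $C^\infty$. The
  conjugates of the system by $H$ then converge to it in $C^r$. For
  integer $r$ this follows from the uniform continuity of the
  derivatives of order $r$, and for non-integer $r$ from the fact that
  the system is a $C^r$ limit of smooth ones. Each conjugate has an
  orbit through $p_1,\dots,p_m$ in this order.
\end{proof}

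\section{Compressible perturbations and transit times}
\label{sec:transit}

We now begin the proof of Theorem~\ref{mthm:connect}. In this section
we join $U$ to $V$ using a perturbation whose divergence vanishes
outside these two sets.

\subsection{A tube with an inlet and an outlet}
\label{sec:tube}

Shrinking $U$ and $V$, we may assume that they are disjoint. Put
$n=d-1$. Join a point of $U$ to a point of $V$ by a smooth embedded
arc in $W$. A thin tubular neighborhood of the arc gives a smooth
embedding $\Phi$ of a neighborhood of $[0,1]^n\times[0,3]$ into $W$
such that
\[
  E_0:=\Phi\big([0,1]^n\times[0,1]\big)\subset U,
  \qquad
  E_1:=\Phi\big([0,1]^n\times[2,3]\big)\subset V .
\]
We call $Q=\Phi([0,1]^n\times[0,3])$ the \emph{tube}, $E_0$ its
\emph{inlet} and $E_1$ its \emph{outlet}. We use
$(y,z)\in[0,1]^n\times[0,3]$ as coordinates on $Q$. The projection
\[
  \pi:Q\to[0,1]^n,\qquad \pi(y,z)=y,
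\]
is Lipschitz for the distance of $M$. Let $\Lambda$ be a Lipschitz
constant for it.

In these coordinates $\mu=J\,dy\,dz$, with $J$ smooth and positive.
If $\Div_0$ denotes the Euclidean divergence, then every vector field
$\xi$ on $Q$ satisfies
\begin{equation}\label{eq:div}
  \Div(\xi/J)=(\Div_0\xi)/J .
\end{equation}

Fix a smooth function $\beta$ with compact support in $(0,1)$ and
integral $1$, and let $b(y)=\beta(y_1)\cdots\beta(y_n)$. Fix also a
smooth function $\chi$ with compact support in $(0,3)$ which equals
$1$ on $[1,2]$. Define a smooth vector field on $M$ by
\[
  w=\frac{b(y)\chi(z)}{J(y,z)}\,\partial_z\ \text{ on } Q,
  \qquad w=0\ \text{ outside } Q.
\]
Its flow preserves $Q$ and each fiber of $\pi$. By \eqref{eq:div} we
have $\Div w=b\chi'/J$ on $Q$. This function vanishes outside
$E_0\cup E_1$, and its integral over $E_0$ is $1$. Consequently, for
every measurable set $A\subset M$,
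\begin{equation}\label{eq:flux}
  E_0\subset A\ \text{ and }\ A\cap E_1=\emptyset
  \quad\Longrightarrow\quad
  \int_A\Div w\,d\mu=1 .
\end{equation}
All these objects depend only on $U$, $V$ and $W$.

\subsection{Transit time for flows}

We use Liouville's formula: for a $C^1$ vector field $Y$ and a
measurable set $A$,
\begin{equation}\label{eq:liouville}
  \frac{d}{ds}\,\mu\big(Y^s(A)\big)=\int_{Y^s(A)}\Div Y\,d\mu .
\end{equation}

\begin{proposition}\label{pr:transit-flow}
  Let $X\in\fX^1_\mu(M)$, $\epsilon>0$ and $Y=X+\epsilon w$. There are
  $x\in E_0$ and $0<T\le1/\epsilon$ such that $Y^T(x)\in E_1$ and
  $Y^t(x)\notin E_0\cup E_1$ for $0<t<T$.
\end{proposition}

\begin{proof}
  Consider the increasing family of compact sets
  \[
    A_t=\bigcup_{0\le u\le t}Y^u(E_0),
  \]
  and put $m(t)=\mu(A_t)$. Suppose that $A_{1/\epsilon}$ misses $E_1$.
  For $0\le t\le1/\epsilon$, formulas \eqref{eq:flux} and
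  \eqref{eq:liouville} together with $\Div X=0$ give
  \[
    \frac{d}{ds}\Big|_{s=0}\mu\big(Y^s(A_t)\big)
    =\epsilon\int_{A_t}\Div w\,d\mu=\epsilon .
  \]
  Since $A_{t+s}\supset Y^s(A_t)$ for $s\ge0$, we get
  $m'(t)\ge\epsilon$ at each such $t$ where $m$ is differentiable. The
  function $m$ is nondecreasing. It is therefore differentiable almost
  everywhere, and
  \[
    m(1/\epsilon)\ge m(0)+\int_0^{1/\epsilon}m'(t)\,dt
    \ge\mu(E_0)+1>1 .
  \]
  This is impossible, as $\mu(M)=1$.

  So some orbit segment of duration at most $1/\epsilon$ goes from
  $E_0$ to $E_1$. Stop it at its first visit to $E_1$, and start it at
  its last visit to $E_0$ before that time. The resulting segment has
  the required properties.
\end{proof}

\subsection{Transit time for maps}

Fix $\delta_0>0$ such that the closed $2\delta_0$-neighborhoods of
$E_0$ and $E_1$ are contained in $U$ and $V$ respectively. Let $F_i$
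be the closed $\delta_0$-neighborhood of $E_i$, for $i=0,1$.

\begin{proposition}\label{pr:transit-map}
  Let $f$ be a volume-preserving homeomorphism, and let $\epsilon>0$
  satisfy $\epsilon\|w\|_0<\delta_0$. There are $1\le k\le1/\epsilon$
  and points $x_0,\dots,x_k$ such that
  \begin{itemize}
  \item $x_{j+1}=f\big(w^\epsilon(x_j)\big)$ for $0\le j<k$;
  \item $x_0\in F_0$ and $x_k\in F_1$;
  \item $x_j\notin F_0\cup F_1$ for $0<j<k$.
  \end{itemize}
\end{proposition}

\begin{proof}
  Write $G=f\circ w^\epsilon$. Let $A$ be a compact set which contains
  $F_0$ and misses $F_1$. For $0\le s\le\epsilon$ we have
  $w^{-s}(E_i)\subset F_i$, so $w^s(A)$ contains $E_0$ and misses
  $E_1$. From \eqref{eq:flux}, \eqref{eq:liouville} and the invariance
  of $\mu$ under $f$, we obtain
  \[
    \mu\big(G(A)\big)=\mu\big(w^\epsilon(A)\big)=\mu(A)+\epsilon .
  \]
  Put $A_j=F_0\cup G(F_0)\cup\dots\cup G^j(F_0)$. Then
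  $A_{j+1}\supset G(A_j)$, and so $\mu(A_{j+1})\ge\mu(A_j)+\epsilon$
  as long as $A_j$ misses $F_1$. Hence there is a first $k$ such that
  $A_k$ meets $F_1$, and $k\epsilon\le\mu(A_k)\le1$. Also $k\ge1$,
  because $F_0$ and $F_1$ are disjoint.

  Choose $x_0\in F_0$ with $G^k(x_0)\in F_1$, and let $x_j=G^j(x_0)$.
  If some $x_j$ with $0<j<k$ belonged to $F_0\cup F_1$, there would be
  a shorter orbit from $F_0$ to $F_1$, contrary to the choice of $k$.
\end{proof}

\section{Recovering incompressibility}
\label{sec:correction}

We finish the proof of Theorem~\ref{mthm:connect} by replacing $w$
with a divergence-free field which agrees with it along the orbit
just found. For an integer $N\ge1$, the \emph{$N$-cells} are the $N^n$
open cubes
\[
  D_j=\tfrac1N\big(j+(0,1)^n\big),\qquad j\in\{0,\dots,N-1\}^n .
\]

\begin{proposition}\label{pr:correction}
  There are constants $C'_s$, $s\ge0$, depending only on the choices
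  made in Subsection~\ref{sec:tube}, with the following property. Let
  $N\ge1$, and let $S\subset M\setminus(E_0\cup E_1)$ be a set such
  that $\pi(S\cap Q)$ meets at most half of the $N$-cells. Then there
  is $\widetilde w\in\fX^\infty_\mu(M)$, supported in the interior of
  $Q$, such that
  \[
    \widetilde w=w\ \text{ on } S
    \qquad\text{and}\qquad
    \|\widetilde w\|_s\le C'_s\,N^s\ \text{ for all } s\ge0 .
  \]
\end{proposition}

Nothing is assumed about the shape of $S$ on scales smaller than
$1/N$. In particular the connecting orbit may return arbitrarily close
to itself. We first explain how the proposition gives the theorem.

\begin{proof}[Proof of Theorem~\ref{mthm:connect}]
  (1) Put
  \[
    \epsilon=2(K+2)(\Lambda+2)^n\,N^{-(d-2)} .
  \]
  Since $d\ge3$, we can choose $N_0$ so that $\epsilon\le1$ and
  $\epsilon\|w\|_0\le1$ for all $N\ge N_0$. Take $Y=X+\epsilon w$, and
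  take $x$ and $T$ from Proposition~\ref{pr:transit-flow}. Then
  $T\le1/\epsilon\le N^{d-2}$.

  The curve $S=\{Y^t(x):0<t<T\}$ misses $E_0\cup E_1$ and has length
  at most $(K+1)/\epsilon$. It is thus a union of at most
  $(K+2)N/\epsilon$ arcs of length at most $1/N$. For each such arc
  $\gamma$, the set $\pi(\gamma\cap Q)$ has diameter at most
  $\Lambda/N$, so it meets at most $(\Lambda+2)^n$ of the $N$-cells.
  The number of $N$-cells met by $\pi(S\cap Q)$ is therefore at most
  \[
    (K+2)(\Lambda+2)^n\,\frac N\epsilon=\frac{N^{d-1}}2=\frac{N^n}2 .
  \]

  Let $\widetilde w$ be given by Proposition~\ref{pr:correction}, and
  set $v=\epsilon\widetilde w$. This field is divergence-free, is
  supported in $W$, and satisfies $\|v\|_s\le\epsilon C'_sN^s$, which
  is the required bound. Since $X+v=Y$ on $S$, the curve
  $t\mapsto Y^t(x)$ is an integral curve of $X+v$ on $(0,T)$, and by
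  continuity on $[0,T]$. Hence $x\in E_0\subset U$ and
  $(X+v)^T(x)=Y^T(x)\in E_1\subset V$.

  \smallskip

  (2) Put $\epsilon=2N^{-(d-1)}$, and increase $N_0$ so that
  $\epsilon\|w\|_0<\delta_0$ and $\epsilon C'_0<\delta_0$ for all
  $N\ge N_0$. Take $x_0,\dots,x_k$ from
  Proposition~\ref{pr:transit-map}, so that $k\le1/\epsilon=N^n/2$.
  Let
  \[
    S=\{w^s(x_j):0<j<k,\ 0\le s\le\epsilon\} .
  \]
  This set misses $E_0\cup E_1$, because the points $x_j$ with $0<j<k$
  lie outside $F_0\cup F_1$. The flow of $w$ preserves $Q$ and the
  fibers of $\pi$, so $\pi(S\cap Q)$ has fewer than $k$ points. It
  therefore meets at most half of the $N$-cells.

  Let $\widetilde w$ be given by Proposition~\ref{pr:correction}, and
  set $v=\epsilon\widetilde w$ and $g=v^1\circ f$. Then
  $\|v\|_s\le2C'_sN^{s-(d-1)}$. The arcs which make up $S$ are
  integral curves of $\widetilde w$, so
  \[
    v^1(x_j)=\widetilde w^{\,\epsilon}(x_j)=w^\epsilon(x_j)
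    \qquad\text{for } 0<j<k .
  \]
  Write $x'_j=w^\epsilon(x_j)$. We have $f(x'_{j-1})=x_j$ for
  $0<j\le k$. It follows that $g(x'_{j-1})=x'_j$ for $0<j<k$, and that
  $g^k(x'_0)=v^1(x_k)$. The point $x'_0$ is within $\delta_0$ of
  $F_0$, so it lies in $U$. The point $v^1(x_k)$ is within
  $\|v\|_0<\delta_0$ of $F_1$, so it lies in $V$.
\end{proof}

\subsection{The return flow}
\label{sec:return}

It remains to prove Proposition~\ref{pr:correction}. We need the
classical solution of the divergence equation in a cube (compare
\cite{Mos}), with bounds that do not depend on the support.

\begin{lemma}\label{le:primitive}
  Let $a$ be a smooth function with compact support in $(0,1)^n$ and
  integral zero. There is a smooth vector field $\eta$ with compact
  support in $(0,1)^n$ such that $\Div_0\eta=a$ and
  $\|\eta\|_k\le C''_k\|a\|_k$ for every integer $k\ge0$. The
  constants $C''_k$ depend only on $k$, $n$ and $\beta$.
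\end{lemma}

\begin{proof}
  Set $a_0=a$ and, for $1\le i\le n$,
  \[
    a_i(y)=\beta(y_i)\int_0^1
    a_{i-1}(y_1,\dots,y_{i-1},u,y_{i+1},\dots,y_n)\,du .
  \]
  Each $a_i$ has compact support in $(0,1)^n$, and
  $a_n=b\int a=0$. The function $a_{i-1}-a_i$ has integral zero on
  every line parallel to the $i$-th axis. Hence
  \[
    \eta_i(y)=\int_0^{y_i}
    (a_{i-1}-a_i)(y_1,\dots,y_{i-1},u,y_{i+1},\dots,y_n)\,du
  \]
  has compact support in $(0,1)^n$ as well. The field
  $\eta=(\eta_1,\dots,\eta_n)$ satisfies $\Div_0\eta=a_0-a_n=a$. The
  bounds follow by differentiating these formulas.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:correction}]
  Let $\cJ$ be the set of indices $j$ for which $D_j$ misses
  $\pi(S\cap Q)$. By assumption $\#\cJ\ge N^n/2$. Extend $b$ by zero
  to $\RR^n$ and define
  \[
    b_N(y)=\frac{N^n}{\#\cJ}\sum_{j\in\cJ}b(Ny-j) .
  \]
  The term of index $j$ has compact support in $D_j$ and integral
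  $N^{-n}$. So $b_N$ has integral $1$ and vanishes on $\pi(S\cap Q)$.
  The supports of the terms are disjoint and the factor in front is at
  most $2$. Hence $\|b_N\|_k=O(N^k)$ for every integer $k\ge0$,
  uniformly in $S$.

  The function $a=b-b_N$ has integral zero. Let $\eta$ be given by
  Lemma~\ref{le:primitive}, and consider the vector field on $Q$
  \[
    \xi(y,z)=a(y)\chi(z)\,\partial_z
    -\chi'(z)\sum_{i=1}^n\eta_i(y)\,\partial_{y_i} .
  \]
  It has compact support in the interior of $Q$, and
  \[
    \Div_0\xi=a\chi'-\chi'\Div_0\eta=0 .
  \]
  Let $\widetilde w=\xi/J$ on $Q$ and $\widetilde w=0$ elsewhere. By
  \eqref{eq:div}, $\widetilde w\in\fX^\infty_\mu(M)$.

  At a point $(y,z)\in S\cap Q$ we have $1<z<2$, so $\chi'(z)=0$. We
  also have $b_N(y)=0$. Therefore $\widetilde w=w$ at this point. On
  $S\setminus Q$ both fields vanish.

  Finally, $\Phi$, $J$ and $\chi$ do not depend on $N$ or $S$, while
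  $\|a\|_k$ and $\|\eta\|_k$ are $O(N^k)$. Thus
  $\|\widetilde w\|_k\le C'_kN^k$ for integer $k$. For $s=k+\theta$
  with $0<\theta<1$, the bound follows from the interpolation
  inequality
  \[
    \|\widetilde w\|_s\le
    C\,\|\widetilde w\|_k^{1-\theta}\,\|\widetilde w\|_{k+1}^{\theta}.
    \qedhere
  \]
\end{proof}

\begin{remark}\label{rmk:exponent}
  For maps this construction cannot work when $r>d-1$, and the
  obstruction comes from small divisors. Let $f(y,z)=(y+\omega,z)$ on
  $\TT^n\times\TT$, where $\dist(k\cdot\omega,\ZZ)\ge c|k|^{-n}$ for
  all nonzero $k\in\ZZ^n$, and take a straight tube in the
  $z$-direction. Between the inlet and the outlet, the perturbed map
  has the form
  \[
    (y,z)\mapsto\big(y+\omega,\,z+\varphi(y)\big),
    \qquad \int\varphi=0 .
  \]
  The numbers $k\cdot\omega$ with $|k|\le R$ are separated modulo $1$
  by at least $c(2R)^{-n}$. Hence
  \[
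    \sum_{0<|k|\le R}\dist(k\cdot\omega,\ZZ)^{-2}=O(R^{2n}).
  \]
  If $r>n$, the Cauchy-Schwarz inequality on dyadic blocks of Fourier
  coefficients then shows that $u(y+\omega)-u(y)=\varphi(y)$ has a
  solution with $\|u\|_0=O(\|\varphi\|_r)$. So the Birkhoff sums of a
  $C^r$ small $\varphi$ are uniformly small, and no orbit gets from
  the inlet to the outlet. We do not know the largest range of $r$ in
  which Theorems~\ref{mthm:flows} and~\ref{mthm:diffeos} hold.
\end{remark}

\end{document}
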